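\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Unboundedness of Hofer's distance on the space of equators in $S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\rmax}{\wt{\max}}
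\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}

\maketitle

\begin{abstract}
\noindent
We prove the equator conjecture: the space of area bisecting circles in $S^2$
has infinite diameter in Hofer's metric. In fact, it contains a bi-Lipschitz
copy of the lattice $\Z^\infty$ with the $\ell^1$-norm.
\end{abstract}

\section{Introduction}\label{intro}

One can ask two questions about a Lagrangian submanifold and a standard model
for it: whether they are Hamiltonian isotopic, and how much energy such an
isotopy requires. In $S^2\times S^2$, the first question was answered for
spheres by Hind~\cite{Hind}, and for monotone fibered tori with two suitable
sections in their complement by Cieliebak and Schwingenheuer~\cite{CS}; see
also~\cite{DGI}. The second question concerns the {\em Hofer distance}
$$
   d(L,L'):=\inf\{\|H\| \mid \phi_H^1(L)=L'\},\qquad
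   \|H\|:=\int_0^1(\max H_t-\min H_t)\,dt,
$$
which is a metric on each Hamiltonian isotopy class (Chekanov~\cite{Che}). It is
known to be unbounded for diameters of the disk (Khanevsky~\cite{Kha}), for the
real part of the ball (Seyfaddini~\cite{Sey}), and for many closed Lagrangians
(Usher~\cite{Ush}, Zapolsky~\cite{Zap}). These results leave out the simplest
monotone Lagrangian in a closed manifold, which is the subject of this paper.

An {\em equator} is an embedded circle in $S^2$ which divides the area into
halves. The equators form one Hamiltonian isotopy class $\EE$. They are the
cross-sections of the tori in~\cite{CS}: a monotone fibered torus is swept out by
parallel transport of an equator which is invariant under the holonomy. The
unknotting in~\cite{CS} proceeds by correcting the holonomy with a Hamiltonian
term, whose size is then absorbed by inflation. So it is natural to ask whether a
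correction of {\em bounded} size can always make an equator invariant, that is,
whether $\EE$ is bounded. The {\em equator conjecture} (see the problem list
in~\cite[Chapter 14]{MS}, and~\cite{ST}) predicts that it is not. One source of
difficulty is that the spectral norm and the boundary depth, the usual lower
bounds for $d$, are both bounded on $\EE$ (Kislev--Shelukhin~\cite{KS}).

Denote by $\Z^\infty$ the group of finitely supported integer sequences with the
norm $|n|=\sum_i|n_i|$. Our main result is

\begin{thm}[Main Theorem]\label{thm:main}
The space $(\EE,d)$ of equators in $S^2$ has infinite diameter. More precisely,
there exist a constant $c>0$ and equators $E_n$, $n\in\Z^\infty$, such that
$$
   c\,|n-n'|\leq d(E_n,E_{n'})\leq 48\,c\,|n-n'|\qquad
   \text{for all }n,n'\in\Z^\infty.
$$
\end{thm}

In particular, $\EE$ contains quasi-flats of all dimensions. The proof also
produces a single map whose iterates move all equators far away. Recall that a
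Hamiltonian diffeomorphism is {\em autonomous} if it is generated by a
time-independent function.

\begin{thm}\label{thm:aut}
There exist $\varphi\in\Ham(S^2)$ and $c,c'>0$ such that for all $n,m\geq 1$:

(a) $d(E,\varphi^n(E))\geq cn$ for every equator $E$;

(b) the Hofer distance from $\varphi^n$ to every product of $m$ autonomous
diffeomorphisms is at least $cn-c'(m-1)$.
\end{thm}

For $m=1$, part (b) proves in the case of $S^2$ the conjecture of Polterovich and
Shelukhin~\cite{PS1} that there are Hamiltonian diffeomorphisms arbitrarily far
from the autonomous ones. The consequence for fibered tori is stated in
Corollary~\ref{cor:tori}.

\begin{remark}
Our starting point is an idea of Serraille and Trifa~\cite{ST}. Following work
of Mak and Smith~\cite{MaS}, invariants of Hamiltonian diffeomorphisms were
associated to links of circles in $S^2$ by Cristofaro-Gardiner, Humili\`ere, Mak,
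Seyfaddini and Smith~\cite{CGHMSS} and by Polterovich and Shelukhin~\cite{PS2}.
Using a K\"unneth formula in Heegaard Floer homology, Serraille and Trifa showed
that certain linear combinations of the link quasimorphisms of~\cite{CGHMSS}
vanish on the stabiliser of an equator. So the conjecture holds unless these
combinations vanish identically, an alternative which they left open.

The main new point of this paper is a nonvanishing result for combinations of
this kind (Proposition~\ref{prop:values}). We also construct the link
quasimorphisms in a way that reduces the K\"unneth formula to Moser's theorem. We
do not need, and do not prove, that our versions coincide with those
in~\cite{CGHMSS}. The only input from Floer theory is the quasimorphism of Entov
and Polterovich on $\CP^3$.
\end{remark}

Here is an outline of the proof. Consider $k$ parallel circles which cut a sphere
into two disks of area $\lambda$ and $k-1$ annuli of area $\kappa<\lambda$.
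Unordered $k$-tuples of points on the sphere form $\CP^k$, and for a suitable
symplectic form the product of the circles is the Clifford torus. So a
quasimorphism for $\CP^k$ gives rise to a quasimorphism $\ell_{k,\lambda}$ for the
sphere. In Section~\ref{sec:qm} we choose quasimorphisms for $\CP^3$, $\CP^2$ and
$\CP^1$ that are related by symplectic reduction. In Section~\ref{sec:stand} we
show that confining one of the $k$ points to the last circle is an instance of
this reduction. This yields the following rule: {\em on Hamiltonians that vanish
near the last disk, one may remove the last circle and decrease the area of that
disk by $\kappa$ without changing the value of $\ell$.}

In Section~\ref{sec:links} we take a sphere of area $6$, a number $\lambda$
slightly larger than $2$, and set
$$
   q_\lambda:=\ell_{2,\lambda}+\ell_{1,3}-\ell_{3,\lambda}.
$$
Here $\kappa\approx 2$ for two circles and $\kappa\approx 1$ for three circles.
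The rule implies that $q_\lambda$ vanishes on all maps that preserve an equator.
To see that $q_\lambda\neq 0$, we slit the middle third of the sphere along a
meridian to get a disk $W$ of area $\lambda$. Its complement is a dumbbell whose
two lobes have area about $2$. We compose a Hamiltonian which is constant on
$\p W$ with a small bump on the neck of the dumbbell. For $\ell_{3,\lambda}$ the
rule shrinks each lobe by $1$. The dumbbell survives, and the bump makes the
result insensitive to the value on $\p W$. For $\ell_{2,\lambda}$ the rule
shrinks one lobe almost to a point. The neck can then be retracted at almost no
cost, and the result is the value on $\p W$.

\section{Monotone quasimorphisms}\label{sec:qm}

\subsection{Hamiltonians and quasimorphisms}

Let $(X,\om)$ be a closed connected symplectic manifold. The smooth functions
$H:[0,1]\times X\to\R$ form a group $\HH(X)$ under
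$$
   (H\#K)_t:=H_t+K_t\circ(\phi_H^t)^{-1},
$$
where $\phi_H^t$ is the Hamiltonian flow. We have
$\phi_{H\#K}^t=\phi_H^t\phi_K^t$, and the inverse $\ol H$ of $H$ satisfies
\begin{equation}\label{eq:inverse}
   (\ol H\#K)_t=(K_t-H_t)\circ\phi_H^t.
\end{equation}
Let $\NN(X)$ be the normal subgroup of those $H$ whose flow is a contractible
loop in $\Ham(X)$ and whose integral over $[0,1]\times X$ is zero. Thus
$\HH/\NN\cong\wt\Ham(X)\times\R$. The conjugates of $H$ in this quotient are
represented by the Hamiltonians $H\circ g$ with $g\in\Ham(X)$. We write $\|g\|$
for the Hofer norm, the infimum of $\|H\|$ over all $H$ with $\phi_H^1=g$.

{\bf Homotopies. }
Let $H^s$, $s\in[0,1]$, be a smooth family in $\HH(X)$ with $H^0=0$. The path
$s\mapsto\phi_{H^s}^1$ is generated by
\begin{equation}\label{eq:transfer}
   K_s:=\int_0^1(\p_sH_t^s)\circ\phi_{H^s}^t\circ(\phi_{H^s}^1)^{-1}\,dt,
\end{equation}
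and $K$ has the same total integral as $H^1$. So $K$ and $H^1$ agree in
$\HH/\NN$. Every element of $\NN$ is the end point of such a family in $\NN$. For
a family in $\NN$ each $K_s$ is constant with mean zero, so $K=0$.

{\bf Quasimorphisms. }
A real function $\zeta$ on a group is a {\em quasimorphism of defect at most $D$}
if $|\zeta(gh)-\zeta(g)-\zeta(h)|\leq D$ for all $g,h$. It is {\em homogeneous}
if $\zeta(g^m)=m\zeta(g)$ for all $m\in\Z$. We will use the following standard
facts, see~\cite{Cal}. The {\em homogenisation} $\lim_{m\to\infty}\zeta(g^m)/m$
of $\zeta$ is a homogeneous quasimorphism of defect at most $4D$. A homogeneous
quasimorphism is invariant under conjugation and additive on commuting elements.
If it vanishes on a normal subgroup, then it descends to the quotient.

\begin{definition}
A {\em monotone quasimorphism of weight $k>0$} on $X$ is a homogeneous
quasimorphism $\zeta:\HH(X)/\NN(X)\to\R$ such that
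\begin{itemize}
\item $\zeta(H)\leq 0$ whenever $H\leq 0$;
\item $\zeta(a)=k\int_0^1a(t)\,dt$ for functions $a$ that depend only on $t$.
\end{itemize}
It is {\em carried by} a closed subset $Y\subset X$ if $\zeta(H)=0$ whenever all
$H_t$ vanish on $Y$. In this case it is also carried by $g(Y)$ for every
$g\in\Ham(X)$.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $\zeta$ be a monotone quasimorphism of weight $k$ and defect at most $D$.

(a) For all $H,H'$ we have
$$
   k\int_0^1\min(H_t-H_t')\,dt\leq\zeta(H)-\zeta(H')\leq
   k\int_0^1\max(H_t-H_t')\,dt.
$$

(b) Replacing $F$ by $F\circ g$, or $H$ by $H\circ g$, for $g\in\Ham(X)$ changes
$\zeta(F\#H)$ by at most $k\|g\|$.

(c) If $\zeta$ is carried by $Y$ and $H_t'=H_t$ on $\phi_H^t(Y)$ for all $t$,
then $|\zeta(H')-\zeta(H)|\leq D$.
\end{lemma}

\begin{proof}
(a) Functions of $t$ are central in $\HH(X)$. After adding such a function to
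$H'$, it suffices to show that $H\leq H'$ implies $\zeta(H)\leq\zeta(H')$.
By~\eqref{eq:inverse} we have $H=H'\#P$ with $P\leq 0$. In $\HH/\NN$ the power
$H^{\#m}$ is the product of $H'^{\#m}$ and $m$ conjugates of $P$. The product of
these conjugates is represented by a nonpositive function. Hence
$m\zeta(H)\leq m\zeta(H')+D$ for all $m\geq 1$, and the claim follows.

(b) Let $K$ generate $g$. By (a) and conjugation invariance, inserting $K$
anywhere into a product changes $\zeta$ by an amount between $k\int\min K_t\,dt$
and $k\int\max K_t\,dt$. Inserting $\ol K$ changes it by the negative of such an
amount. So conjugating one factor by $K$ changes $\zeta$ by at most $k\|K\|$.

(c) By~\eqref{eq:inverse}, $\ol H\#H'$ vanishes on $Y$, so $\zeta(\ol H\#H')=0$.
\end{proof}

\subsection{Quasimorphisms on projective spaces}

Fix $\lambda>0$. Let $X_k$ be the space $\CP^k$ with the Fubini--Study form
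$\om_\FS$, scaled so that a line has area $(k+1)\lambda$. Let
$\T^k=\{|a_0|=\dots=|a_k|\}$ be the Clifford torus.

\begin{thm}[Entov--Polterovich~\cite{EP1,EP2}, Biran--Entov--Polterovich~\cite{BEP}]
\label{thm:EP}
There exists a monotone quasimorphism $\zeta$ of weight $1$ on $X_3$ such that
$\min_{\T^3}F\leq\zeta(F)\leq\max_{\T^3}F$ for all autonomous $F$.
\end{thm}

Here $\zeta$ is the homogenised spectral invariant of the fundamental class, and
the inequalities express the fact that the Clifford torus is superheavy. It
follows that $\zeta$ is carried by $\T^3$. Indeed, if all $H_t$ vanish on $\T^3$,
then $-F\leq H\leq F$ for autonomous functions $F$ that are arbitrarily small on
$\T^3$. We fix $\zeta$ for $\lambda=1$ and use $H\mapsto\lambda\zeta(H/\lambda)$
for other values of $\lambda$. Then the defect is bounded by one constant $D$ for
all $\lambda\leq 3$, and we only consider such $\lambda$.

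The circle $\R/\Z$ acts on $X_k$ by rotating the last coordinate. The moment map
which vanishes on $\{a_k=0\}$ is $(k+1)\lambda|a_k|^2/|a|^2$. We denote by $Z_k$
its level set of value $\lambda$. Dropping the last coordinate defines the
symplectic reduction
$$
   \pi:Z_k\to X_{k-1},\qquad\text{with}\quad\pi^{-1}(\T^{k-1})=\T^k.
$$
We call $\wt H\in\HH(X_k)$ a {\em lift} of $H\in\HH(X_{k-1})$ if
$\wt H_t=H_t\circ\pi$ on $Z_k$. The flow of a lift preserves $Z_k$ and covers the
flow of $H$. Hence products and inverses of lifts are lifts of the products and
inverses. The next result is a case of Borman's reduction of
quasimorphisms~\cite{Bor}; we include the short proof.

\begin{prop}\label{prop:zeta}
For $k=1,2,3$ there exist monotone quasimorphisms $\zeta_k$ on $X_k$ of weight
$1$ and defect at most $D$, carried by $\T^k$, such that
$\zeta_k(\wt H)=\zeta_{k-1}(H)$ whenever $k\geq 2$ and $\wt H$ is a lift of $H$.
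\end{prop}

\begin{proof}
Let $\zeta_3:=\zeta$, and suppose that $\zeta_k$ has been defined. By
Lemma~\ref{lem:basic}(c), its values on two lifts of $H$ differ by at most $D$.
The same holds for their $m$-th powers, which are lifts of $H^{\#m}$, so the two
values are equal. Thus $\zeta_{k-1}(H):=\zeta_k(\wt H)$ is a well-defined
homogeneous quasimorphism on $\HH(X_{k-1})$ of defect at most $D$.

Consider a family $H^s$ in $\NN(X_{k-1})$ with $H^0=0$, and a smooth family of
lifts $\wt H^s$ with $\wt H^0=0$. The Hamiltonian~\eqref{eq:transfer} of the
family $\wt H^s$ is a lift of that of $H^s$, which is zero. Therefore
$\zeta_k(\wt H^1)=0$, and $\zeta_{k-1}$ vanishes on $\NN$. The remaining
properties hold because nonpositive functions have nonpositive lifts, functions
of $t$ lift to themselves, and lifts of functions vanishing on $\T^{k-1}$ vanish
on $\T^k$.
\end{proof}

\section{Standard embeddings}\label{sec:stand}

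Throughout this section we fix $k\in\{1,2,3\}$ and numbers $0<\kappa<\lambda$,
and we set $\eta:=(\lambda-\kappa)/2$. Let $(S,\om)$ be a $2$-sphere of area
$$
   |S|=2\lambda+(k-1)\kappa.
$$
For $k=1$ the number $\kappa$ plays no role. We denote by $\Conf_k(S)$ the space
of $k$-element subsets of $S$, with the symplectic form induced by
$\om\oplus\dots\oplus\om$. Diffeomorphisms of $S$ act on it, and we denote the
induced maps by the same letters. Our aim is to embed compact subsets of
$\Conf_k(S)$ into $X_k$ in a way that is canonical up to Hamiltonian isotopy and
compatible with the reduction $\pi$. The use of K\"ahler forms on symmetric
products for such purposes goes back to Perutz~\cite{Per}; see
also~\cite{CGHMSS}.

\subsection{K\"ahler forms on the symmetric product}

We view $\CP^k$ as the space of nonzero polynomials $P=a_0+\dots+a_kz^k$ up to
scaling. Passing to roots in $\CP^1=\C\cup\{\infty\}$ identifies $\Conf_k(\CP^1)$
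with the complement of the discriminant. We normalise $d^c$ by
$d^c\log|z|=d\arg z/2\pi$. Then $\om_\FS$ has the potential
$u_\FS:=(k+1)\lambda\log|a|$.

Let $\sigma$ be a positive area form on $\CP^1$ of total area $|\sigma|$. On the
nonzero polynomials $l$ of degree at most one there is a smooth function
$v_\sigma$, unique up to a constant, such that
$v_\sigma(cl)=v_\sigma(l)+|\sigma|\log|c|$ and $dd^cv_\sigma$ is the pullback of
$\sigma$ under the root map. For $P=l_1\cdots l_k$ we set
\begin{equation}\label{eq:u}
   u_\sigma(P):=\sum_iv_\sigma(l_i)+2\eta\sum_{i<j}\log|\det(l_i,l_j)|.
\end{equation}
This does not depend on the factorisation, and it is {\em of degree}
$|\sigma|+(2k-2)\eta$, meaning that scaling $P$ by $c$ adds this multiple of
$\log|c|$. Away from the discriminant $u_\sigma$ is smooth and the second sum is
pluriharmonic, so $dd^cu_\sigma$ is the K\"ahler form on $\Conf_k(\CP^1)$ induced
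by $\sigma$. Along the discriminant $u_\sigma$ tends to $-\infty$.

Fix a {\em regularised maximum}: a smooth convex function $\rmax(s,t)$,
nondecreasing in both variables, which equals $\max(s,t)$ for $|s-t|\geq 1$ and
satisfies $\rmax(s+c,t+c)=\rmax(s,t)+c$. The form $dd^c\rmax(u,u')$ is bounded
below by a pointwise convex combination of $dd^cu$ and $dd^cu'$.

Now suppose that $|\sigma|=|S|$. Then $u_\sigma$ has degree $(k+1)\lambda$, and
for each $M\in\R$ the formula
$$
   \Om_{\sigma,M}:=dd^c\,\rmax(u_\sigma,u_\FS-M)
$$
defines a smooth K\"ahler form on $\CP^k$ cohomologous to $\om_\FS$. We say that
$M$ is {\em large} for a compact set $K\subset\Conf_k(\CP^1)$ if
$u_\sigma>u_\FS-M+1$ on $K$. In this case $\Om_{\sigma,M}=dd^cu_\sigma$ near $K$.

\subsection{Deformations and standard embeddings}

Let us call a symplectic form on $\CP^k$ {\em admissible} if it is cohomologous
to $\om_\FS$ and tames the standard complex structure. The admissible forms make
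up a convex set. A {\em deformation} from $\Om_0$ to $\Om_1$ is a path of
admissible forms $\Om_s$ together with an isotopy $g_s$ such that $g_0=\id$ and
$g_s^*\Om_s=\Om_0$. Deformations can be reversed and concatenated. We need the
following relative version of Moser's theorem.

\begin{lemma}\label{lem:moser}
Let $\Om,\Om'$ be admissible forms with primitives $\alpha,\alpha'$ on an affine
chart $\C^k\subset\CP^k$. Let $N\subset\C^k$ be a submanifold on which
$\alpha'-\alpha$ is exact, and let $N_0\subset N$ be compact.

(a) If $N$ is open, then there is a deformation from $\Om$ to $\Om'$ which is the
identity near $N_0$.

(b) If $N$ is a hypersurface, then there is a deformation from $\Om$ to $\Om'$
which preserves each closed characteristic of $N$ contained in $N_0$.
\end{lemma}

\begin{proof}
Let $\beta$ be a primitive of $\Om'-\Om$ on $\CP^k$. On the chart it differs from
$\alpha'-\alpha$ by an exact form. After subtracting an exact form from $\beta$,
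we may thus assume that its pullback to $N$ vanishes near $N_0$. All the forms
$\Om_s=\Om+s\,d\beta$ have the same pullback to $N$. Along $N$ and near $N_0$, the
Moser vector field defined by $\Om_s(Y_s,\cdot)=-\beta$ is $\Om_s$-orthogonal to
$TN$. So it is zero in case (a), and tangent to the characteristics in case (b).
\end{proof}

\begin{definition}
Let $K\subset\Conf_k(S)$ be compact. Choose an orientation preserving
diffeomorphism $j:S\to\CP^1$, set $\sigma:=j_*\om$, and choose $M$ large for
$j(K)$ and a deformation $g_s$ from $\Om_{\sigma,M}$ to $\om_\FS$. The germ along
$K$ of the symplectic embedding $\iota:=g_1\circ j$ into $X_k$ is called a
{\em standard embedding} of $K$.
\end{definition}

Standard embeddings remain standard when they are restricted, precomposed with a
symplectomorphism of spheres, or followed by a Hamiltonian diffeomorphism of
$X_k$.

\begin{lemma}\label{lem:unique}
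Any two standard embeddings of $K$ differ by a Hamiltonian diffeomorphism of
$X_k$.
\end{lemma}

\begin{proof}
For admissible $\Om$, Moser's construction along the segment from $\Om$ to
$\om_\FS$, with primitives chosen by Hodge theory, gives a symplectomorphism
$m_\Om:(\CP^k,\Om)\to X_k$. It depends smoothly on $\Om$ and is the identity for
$\Om=\om_\FS$. If $(\Om_s,g_s)$ is a deformation ending at $\om_\FS$, then
$m_{\Om_s}g_sm_{\Om_0}^{-1}$ is a symplectic isotopy from $\id$ to
$g_1m_{\Om_0}^{-1}$. It is Hamiltonian because $X_k$ is simply connected. So the
choice of deformation does not matter.

If $M$ and $M'$ are both large, then $\Om_{\sigma,M'}-\Om_{\sigma,M}=dd^cf$ for a
function $f$ on $\CP^k$ which vanishes near $j(K)$. Moser's isotopy for the
primitive $d^cf$ is the identity there, so the choice of $M$ does not matter.

Finally, any two choices of $j$ are connected by a path $j_s$~\cite{Sma}. Since
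the discriminant is irreducible (or empty), $H_1(\Conf_k(S);\R)=0$. So there are
relatively compact open sets $K\subset U\subset U'\subset\Conf_k(S)$ such that
$H_1(U;\R)\to H_1(U';\R)$ is zero. Take $M$ large for all the sets
$j_s(\ol{U'})$. Using the maps $m_\Om$, we obtain a path of symplectic embeddings
$U'\to X_k$ which restrict to standard embeddings of $K$. This path is generated
by closed $1$-forms on $U'$, and these are exact on $U$. Cutting off their
primitives gives the required Hamiltonian isotopy.
\end{proof}

\subsection{Standardisation along a circle}

Suppose now that $k\geq 2$. Let $B\subset S$ be a closed disk of area $\lambda$
and set $V:=S\setminus B$. Let $S'\supset V$ be a sphere obtained by replacing $B$
with a disk of area $\lambda-\kappa=2\eta$. Then $|S'|=2\lambda+(k-2)\kappa$, so
compact subsets of $\Conf_{k-1}(S')$ have standard embeddings into $X_{k-1}$. For
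$\mathbf x\in\Conf_{k-1}(V)$ we denote by $\mathbf x+\p B$ the circle in
$\Conf_k(S)$ obtained by adding a point of $\p B$ to $\mathbf x$. The goal of this
subsection is

\begin{prop}[Standardisation along a circle]\label{prop:circle}
For every compact set $K'\subset\Conf_{k-1}(V)$ there exist standard embeddings
$\iota$ of $K'+\p B$ into $X_k$ and $\iota'$ of $K'$ into $X_{k-1}$ such that
$$
   \iota(\mathbf x+\p B)=\pi^{-1}\bigl(\iota'(\mathbf x)\bigr)\qquad
   \text{for all }\mathbf x\in K'.
$$
\end{prop}

\begin{proof}
Choose a closed disk $\Delta\subset V$ with
$K'\subset\Conf_{k-1}(\mathrm{int}\,\Delta)$, and identify it with the unit disk
in $\C$ by an orientation preserving diffeomorphism. Let $U$ be a relatively
compact neighbourhood of $K'$ in $\Conf_{k-1}(\mathrm{int}\,\Delta)$. We regard
its points as monic polynomials $Q=\prod_i(z-z_i)$ of degree $k-1$. We will work
in the affine chart $\{a_{k-1}=1\}$ of $\CP^k$, whose points we write as
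$Q+wz^k$ with $Q$ monic of degree $k-1$ and $w\in\C$.

Note that if two area forms $\sigma,\sigma'$ agree on $\Delta$, then the function
$y\mapsto(v_\sigma-v_{\sigma'})(z-y)$ is harmonic on the disk $\Delta$.
Consequently,
\begin{equation}\label{eq:harmonic}
   u_\sigma-u_{\sigma'}\text{ is the real part of a holomorphic function on }U.
\end{equation}
In particular, $d^c(u_\sigma-u_{\sigma'})$ is exact on $U$. The proof has 4
steps.

{\em Step 1. An invariant form. }
Let $\sigma_0$ be an area form on $\CP^1$ of total area $|V|$ which agrees with
$\om$ on $\Delta$. Let $p(Q):=u_{\sigma_0}(Q)$ be the function~\eqref{eq:u} for
$k-1$ points. Its degree is $|V|+(2k-4)\eta=k\lambda-2\eta$. Define
$$
   \rho(w):=\frac{\lambda+\eta}{2}\log\bigl(\eta+\lambda|w|^2\bigr),\qquad
   \text{so that}\quad\frac{\p\rho}{\p\log|w|}=\lambda\ \text{ for }|w|=1.
$$
Where $Q$ has simple roots, $p(Q)+\rho(w)$ is smooth and strictly
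plurisubharmonic. It is bounded above by $((k+1)\lambda-\eta)\log|a|$ plus a
constant. So $p+\rho-u_\FS$ tends to $-\infty$ both at infinity in the chart and
where roots of $Q$ collide. Set
$$
   u^0:=\rmax(p+\rho,\,u_\FS-M_0),
$$
with $M_0$ so large that $u^0=p+\rho$ near $\ol U\times\{|w|=1\}$. Then
$\Om^0:=dd^cu^0$ agrees with $\om_\FS$ outside a compact subset of the chart. It
thus extends to an admissible K\"ahler form, which is invariant under rotation of
the last coordinate.

{\em Step 2. Its reduction. }
The moment map of $\Om^0$ which vanishes on $\{a_k=0\}$ is $\p u^0/\p\log|w|$.
Along each nontrivial orbit of the complexified action it increases strictly from
$0$ to $(k+1)\lambda$. So its level set $Z^0$ of value $\lambda$ is a circle
bundle over $\CP^{k-1}$, by dropping the last coordinate, and the reduced form
$\ol\Om^0$ is K\"ahler. Over $Q\in U$ the fibre of $Z^0$ is the circle
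$\{Q\}\times\{|w|=1\}$.

The same description of the level set applies to all forms on the segment from
$\Om^0$ to $\om_\FS$. Moser's construction with an invariant primitive gives an
equivariant deformation $f_s$ along this segment. It preserves the fixed
hyperplane $\{a_k=0\}$, hence intertwines the normalised moment maps. Therefore it
descends to a deformation $\ol f_s$ on $\CP^{k-1}$ from $\ol\Om^0$ to $\om_\FS$,
and
\begin{equation}\label{eq:equivariant}
   f_1\bigl(\{Q\}\times\{|w|=1\}\bigr)=\pi^{-1}\bigl(\ol f_1(Q)\bigr)\qquad
   \text{for }Q\in U.
\end{equation}

We claim that $\iota':=\ol f_1$ is a standard embedding of $K'$. Extend the
identification of $\Delta$ to a diffeomorphism $j':S'\to\CP^1$, set
$\sigma':=j'_*\om$, and take $M'$ large for $\ol U$. Over the chart of monic
polynomials, $Z^0$ has a section with $w$ real and positive. The pullback of
$d^cu^0$ under this section is a primitive of $\ol\Om^0$ which equals $d^cp$ on
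$U$. On the same chart, $\Om_{\sigma',M'}$ has a primitive which equals
$d^cu_{\sigma'}$ on $U$. By~\eqref{eq:harmonic} and Lemma~\ref{lem:moser}(a),
there is a deformation from $\Om_{\sigma',M'}$ to $\ol\Om^0$ which is the identity
near $K'$. Concatenating it with $\ol f_s$ proves the claim.

{\em Step 3. Sending the circle to infinity. }
For $\tau>0$ let $T_\tau$ be the linear automorphism of $\CP^k$ that multiplies
$a_k$ by $-1/\tau$. Consider the holomorphic map
$$
   e_\tau(Q,w):=T_\tau\bigl[(1-\tau wz)Q\bigr]
   =\bigl[\,Q+wz^k-\tau w(zQ-z^k)\,\bigr].
$$
The second expression is smooth at $\tau=0$, and $e_0$ is the inclusion of the
chart. By the isotopy extension theorem there is an isotopy $g_\tau$, defined for
small $\tau\geq 0$ and compactly supported in the chart, such that $g_0=\id$ and
$g_\tau=e_\tau$ on the hypersurface
$$
   N:=U\times\{|w|=1\}.
$$
Taming is an open condition. So we can fix $0<\tau<1/k$ such that the forms
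$(g_s)_*\Om^0$ are admissible for $0\leq s\leq\tau$.

Now choose $j:S\to\CP^1$ which extends the identification of $\Delta$ and maps
$B$ onto $\{|z|\geq 1/\tau\}$. Set $\sigma:=j_*\om$ and take $M$ large for
$j(\ol U+\p B)$. The polynomial $(1-\tau wz)Q$ has the additional root
$1/(\tau w)$. Hence, if $\mathbf x\in U$ corresponds to $Q$, then
\begin{equation}\label{eq:circles}
   T_\tau\bigl(j(\mathbf x+\p B)\bigr)=g_\tau\bigl(\{Q\}\times\{|w|=1\}\bigr).
\end{equation}
Let $\Om^1:=(T_\tau)_*\Om_{\sigma,M}$, and let $u^1$ be its potential in the chart
induced by that of $\Om_{\sigma,M}$. By~\eqref{eq:u}, we have near $N$
\begin{align*}
   u^1\circ e_\tau &= u_\sigma(Q)+v_\sigma(1-\tau wz)
   +2\eta\sum_i\log|1-\tau wz_i| \\
   &\quad-(k+1)\lambda\log\Bigl|1+\tau w\sum_iz_i\Bigr|,
\end{align*}
where the last term comes from normalising $a_{k-1}$ to $1$. Since $\tau<1/k$,
the last two terms are real parts of holomorphic functions.
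By~\eqref{eq:harmonic}, so is $u_\sigma(Q)-p(Q)$. The function
$w\mapsto v_\sigma(1-\tau wz)$ is smooth on the unit disk, and the integral of its
$dd^c$ over this disk is $|B|=\lambda$. So its $d^c$ has the same period $\lambda$
over $\{|w|=1\}$ as $d^c\rho$. Altogether,
$$
   g_\tau^*d^cu^1-d^cu^0\quad\text{is exact on }N.
$$
The characteristics of $N$ for $\Om^0=dd^c(p+\rho)$ are the circles
$\{Q\}\times\{|w|=1\}$. By Lemma~\ref{lem:moser}(b), applied to $g_\tau(N)$, there
is a deformation from $\Om^1$ to $(g_\tau)_*\Om^0$ which preserves each of the
circles~\eqref{eq:circles} with $\mathbf x\in K'$.

{\em Step 4. Conclusion. }
We concatenate the deformations
$$
   \Om_{\sigma,M}\ \longrightarrow\ \Om^1\ \longrightarrow\ (g_\tau)_*\Om^0
   \ \longrightarrow\ \Om^0\ \longrightarrow\ \om_\FS .
$$
The first is given by a path of diagonal automorphisms from $\id$ to $T_\tau$, the
second is the one just constructed, the third is the reverse of $g_s$, and the
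fourth is $f_s$. By~\eqref{eq:circles} and~\eqref{eq:equivariant}, the resulting
standard embedding $\iota$ maps $\mathbf x+\p B$ onto
$\pi^{-1}(\iota'(\mathbf x))$ for every $\mathbf x\in K'$.
\end{proof}

\section{Quasimorphisms vanishing on the stabiliser}\label{sec:links}

\subsection{Link quasimorphisms}

We keep the notation of the previous section. By a {\em link} we mean disjoint
circles $L_1,\dots,L_k\subset S$, numbered consecutively, which cut $S$ into two
disks of area $\lambda$ and $k-1$ annuli of area $\kappa$. Any two links are
related by a Hamiltonian diffeomorphism. A link $L$ defines the Lagrangian torus
$T_L:=L_1\times\dots\times L_k\subset\Conf_k(S)$. If $k\geq 2$ and $L_k=\p B$,
with the other circles in $V$, then $L':=(L_1,\dots,L_{k-1})$ is a link in $S'$.

\begin{lemma}\label{lem:clifford}
Every standard embedding maps $T_L$ onto a torus which is Hamiltonian isotopic to
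$\T^k$. In particular, this torus carries $\zeta_k$.
\end{lemma}

\begin{proof}
For $k=1$ both are equators. For $k\geq 2$, by Lemma~\ref{lem:unique} it suffices
to consider the embedding of Proposition~\ref{prop:circle} with $K'=T_{L'}$. It
maps $T_L$ onto $\pi^{-1}(\iota'(T_{L'}))$. By induction, $\iota'(T_{L'})$ is
Hamiltonian isotopic to $\T^{k-1}$, and we lift this isotopy to $X_k$.
\end{proof}

\begin{prop}\label{prop:link}
There exist monotone quasimorphisms $\ell_{k,\lambda}$ on $S$, of weight $k$ and
defect at most $28D$, with the following properties:

(a) they are invariant under symplectomorphisms between spheres;

(b) if $H_t$ equals a constant $b_i(t)$ on the $i$-th circle of some link, for all
$i$ and $t$, then $\ell_{k,\lambda}(H)=\sum_i\int_0^1b_i(t)\,dt$;

(c) if $k\geq 2$ and $H$ has compact support in $V$, then $\ell_{k,\lambda}(H)$
on $S$ equals $\ell_{k-1,\lambda}(H)$ on $S'$.
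\end{prop}

Property (c) is the analogue of the K\"unneth formula used in~\cite{ST}.

\begin{proof}
Fix a link $L$. For $H\in\HH(S)$, the function
$H^{(k)}(\mathbf x):=\sum_{x\in\mathbf x}H(x)$ generates the induced flow on
$\Conf_k(S)$. Let $K_H:=\bigcup_t\phi_H^t(T_L)$. A {\em model} of $H$ is a
Hamiltonian $G\in\HH(X_k)$ such that, for some standard embedding $\iota$ of
$K_H$,
$$
   G_t\circ\iota=H_t^{(k)}\quad\text{on }\phi_H^t(T_L)\text{ for all }t.
$$
Models exist: take a standard embedding $\iota$ of any compact set
$K\supset K_H$, multiply $H^{(k)}$ by a cutoff function which equals $1$ near
$K$, and transport the result to $X_k$ by $\iota$. The flow of such a {\em cutoff
model} agrees with the flow of $H^{(k)}$ along all trajectories that stay in $K$.

By Lemma~\ref{lem:clifford} and Lemma~\ref{lem:basic}(c), the value of $\zeta_k$
on any model is within $D$ of its value on a cutoff model for the same embedding.
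By Lemma~\ref{lem:unique} and conjugation invariance, the values of $\zeta_k$ on
any two models of $H$ therefore differ by at most $2D$. Let $c(H)$ be one of these
values.

Given $H$ and $H'$, take cutoff models $G,G'$ for the same embedding of a set $K$
that contains $\phi_H^s\phi_{H'}^t(T_L)$ for all $s,t$. Then $G\#G'$ is a model of
$H\#H'$. So $c$ is a quasimorphism on $\HH(S)$ of defect at most $7D$. We define
$\ell_{k,\lambda}$ as its homogenisation. Thus
\begin{equation}\label{eq:ell}
   \ell_{k,\lambda}(H)=\lim_{m\to\infty}\frac{\zeta_k(G_m)}{m}\qquad
   \text{for any models $G_m$ of $H^{\#m}$.}
\end{equation}

Let $H^s$ be a family in $\NN(S)$ with $H^0=0$. Form cutoff models $G^s$ using one
embedding and one cutoff function, for a set $K$ containing all $K_{H^s}$. On
$\iota(T_L)$, the Hamiltonian~\eqref{eq:transfer} of the family $G^s$ is the sum
over the $k$ points of the Hamiltonian~\eqref{eq:transfer} of $H^s$, which is
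zero. Hence $\zeta_k(G^1)=0$. So $c$ is bounded on $\NN(S)$, and
$\ell_{k,\lambda}$ vanishes there. If $H\leq 0$, then its powers have nonpositive
cutoff models, so $\ell_{k,\lambda}(H)\leq 0$. If $H_t=b_i(t)$ on $L_i$, then the
flow of $H$ preserves $L$ and $m\sum_ib_i(t)$ is a model of $H^{\#m}$. This proves
(b) for the link $L$, and shows that $\ell_{k,\lambda}$ is a monotone
quasimorphism of weight $k$.

The construction is natural under symplectomorphisms of pairs $(S,L)$. Since all
links in $S$ are Hamiltonian isotopic and $\ell_{k,\lambda}$ is conjugation
invariant, it does not depend on $L$. This proves (a) and (b).

For (c), choose $L$ with $L_k=\p B$ and the other circles in $V$. Apply
Proposition~\ref{prop:circle} to $K':=\bigcup_t\phi_H^t(T_{L'})$, and let $G'$ be
a model of $H$ on $S'$ for the embedding $\iota'$. Since $H$ vanishes near $\p B$,
every lift $G$ of $G'$ is a model of $H$ on $S$ for the embedding $\iota$. By
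Proposition~\ref{prop:zeta} we have $\zeta_k(G)=\zeta_{k-1}(G')$. Applying this to
the powers of $H$, we obtain (c) from~\eqref{eq:ell}.
\end{proof}

{\bf Coordinates. }
For $a<b$ let $S(a,b)$ be the sphere of area $b-a$ obtained from
$\R/\Z\times[a,b]$, with the form $d\theta\wedge dx$, by collapsing the two
boundary circles. In these terms, property (c) says that
\begin{equation}\label{eq:rule}
   \ell_{k,\lambda}(H)\text{ on }S(a,b)=\ell_{k-1,\lambda}(H)\text{ on }
   \begin{cases}
      S(a,b-\kappa) & \text{if }\operatorname{supp}H\subset\{x<b-\lambda\},\\
      S(a+\kappa,b) & \text{if }\operatorname{supp}H\subset\{x>a+\lambda\},
   \end{cases}
\end{equation}
where $\kappa=(b-a-2\lambda)/(k-1)$.

\subsection{A linear combination}

Rescaling the area form only rescales Hofer's metric, so from now on we take
$S^2=S(-3,3)$. For $2<\lambda<3$ this sphere has links with three circles and
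$\kappa=3-\lambda$, as well as links with two circles and $\kappa=6-2\lambda$. In
both cases $0<\kappa<\lambda$. So we can define
$$
   q_\lambda:=\ell_{2,\lambda}+\ell_{1,3}-\ell_{3,\lambda}.
$$
The weights add up to zero, so $q_\lambda$ descends to $\wt\Ham(S^2)$. Since
$\pi_1\Ham(S^2)=\Z/2$ is finite, it descends further to a homogeneous
quasimorphism on $\Ham(S^2)$. Its defect is at most $D':=84D$, and by
Lemma~\ref{lem:basic}(a) it satisfies
\begin{equation}\label{eq:lipschitz}
   |q_\lambda(\varphi)-q_\lambda(\psi)|\leq 3\,\|\varphi\psi^{-1}\|.
\end{equation}

\begin{prop}\label{prop:vanishing}
The quasimorphism $q_\lambda$ vanishes on every diffeomorphism that preserves an
equator, and on every autonomous diffeomorphism. Moreover,
\begin{equation}\label{eq:lower}
   d\bigl(E,\varphi(E)\bigr)\geq\tfrac13\,|q_\lambda(\varphi)|\qquad
   \text{for all }E\in\EE,\ \varphi\in\Ham(S^2).
\end{equation}
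\end{prop}

\begin{proof}
Suppose first that $H$ has compact support in $\{x<0\}$. Then $\ell_{1,3}(H)=0$ by
Proposition~\ref{prop:link}(b). One application of~\eqref{eq:rule} turns
$\ell_{2,\lambda}(H)$ into $\ell_{1,\lambda}(H)$ on $S(-3,2\lambda-3)$. Two
applications, via $S(-3,\lambda)$, turn $\ell_{3,\lambda}(H)$ into the same
number. So $q_\lambda(\phi_H^1)=0$. By conjugation invariance, this holds whenever
$H$ has compact support in an open disk of area at most $3$.

Let $\varphi$ preserve an equator. Then $\varphi^2$ preserves both sides of it. By
Lemma~\ref{lem:stab}, $\varphi^2$ is a limit in Hofer's metric of products of two
commuting maps of the kind just considered. So $q_\lambda(\varphi)=0$
by~\eqref{eq:lipschitz}. If $\varphi$ is arbitrary and $\psi(E)=\varphi(E)$, then
$q_\lambda(\psi^{-1}\varphi)=0$ and hence $|q_\lambda(\varphi)|\leq 3\|\psi\|$.
This proves~\eqref{eq:lower}.

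Finally, let $H$ be autonomous. By~\eqref{eq:lipschitz} we may assume that $H$ is
Morse. The components of its level sets form a finite tree, on which the area
defines a measure. A median of this tree (as in~\cite{EP1}) is a component $Y$ of
a level set whose complement consists of open disks of area at most $3$. After
subtracting a constant and a $C^0$-small change, $H$ vanishes near $Y$. It is then
a finite sum of functions with compact supports in these disks. Their flows
commute, so $q_\lambda(\phi_H^1)=0$.
\end{proof}

\subsection{A Hamiltonian on a slit band}

Now we construct the diffeomorphisms on which $q_\lambda$ does not vanish. The
order of the choices is important: we first choose $\eps$, then $\delta$, and then
an arbitrary profile $h$.

{\bf The bump. }
Pick smooth functions $F_0,G_0:\R/\Z\times\R\to[0,1]$ with
$$
   \operatorname{supp}F_0\subset(-\tfrac14,\tfrac14)\times(-\tfrac12,\tfrac12),
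   \qquad
   \operatorname{supp}G_0\subset(\tfrac18,\tfrac78)\times(-\tfrac12,\tfrac12),
$$
and $F_0+G_0\geq 1$ on the band $\{|x|\leq\frac14\}$. Set $F:=\eps F_0$ and
$G:=\eps G_0$. Since $(F\#G)_t=\eps(F_0+G_0\circ\phi_{F_0}^{-\eps t})$, we can fix
$0<\eps<1$ so small that
\begin{equation}\label{eq:FG}
   F\#G\geq\tfrac78\,\eps\qquad\text{on }\{|x|\leq\tfrac14\}.
\end{equation}

{\bf The disks. }
Fix $0<\delta\leq\eps/320$. The open rectangle $(0,1)\times(-1-\delta,1+\delta)$
has area $2+2\delta$. In it we choose a closed strictly convex disk $W_{2+\delta}$
of area $2+\delta$ with smooth boundary, symmetric about the centre of the
rectangle. For $r\in[2,2+\delta]$, let $W_r$ be the concentric homothetic copy of
area $r$. For $\delta$ sufficiently small, $W_2$ contains the support of $G$.

{\bf The profile. }
A {\em profile} is a smooth function $h:[2,2+\delta]\to[0,\eps]$ which equals
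$\eps$ near $2$ and $0$ near $2+\delta$. Let $H_h$ be the autonomous Hamiltonian
that equals $\eps$ on $W_2$, $h(r)$ on $\p W_r$, and $0$ outside $W_{2+\delta}$.
Then $G\leq H_h\leq\eps$. We set
$$
   P_h:=F\#H_h,\qquad\Psi_h:=\phi_{P_h}^1=\phi_F^1\circ\phi_{H_h}^1.
$$
Note that $\|\Psi_h\|\leq 2\eps$. The Hamiltonian $P_h$ has support in
$\{|x|<1+\delta\}$, so it is defined on every sphere $S(a,b)$ with $a<-1-\delta$
and $b>1+\delta$. Only such spheres will occur below. The estimates in the next
two lemmas are independent of $h$, however rapidly it oscillates.

\begin{lemma}\label{lem:shift}
The values of $\ell_{k,\lambda}(P_h)$ on $S(a,b)$ and on $S(a+s,b+s)$ differ by at
most $2k|s|$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:link}(a), shifting the sphere by $s$ has the same effect
as shifting $F$ and $H_h$ by $-s$ in the $x$-direction. The support of $H_h$ misses
the meridian $\theta=0$. So the shift of $H_h$ is realised by the flow of
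$\pm s\theta$, $\theta\in(0,1)$, cut off outside the region swept by this support.
This flow has Hofer norm at most $|s|$. The same applies to $F$, whose support
misses the meridian $\theta=\frac12$. Now apply Lemma~\ref{lem:basic}(b) twice.
\end{proof}

\begin{lemma}\label{lem:one}
Consider $\ell_{1,\lambda}$ on a sphere $S(a,b)$ of area $2\lambda$, with
horizontal equator $E=\{x=x_0\}$, $x_0=(a+b)/2$.

(a) If $|x_0|<\frac14$, then $\frac78\,\eps\leq\ell_{1,\lambda}(P_h)\leq\eps$.

(b) If $2<\lambda<2+\delta$ and $-1\leq x_0\leq-1+3\delta$, then
$|\ell_{1,\lambda}(P_h)-h(\lambda)|\leq 4\delta$.
\end{lemma}

\begin{proof}
(a) We have $P_h\geq F\#G\geq 0$. By~\eqref{eq:FG}, $P_h$ dominates a function of
$x$ that equals $\frac78\eps$ on $E$. This gives the lower bound, by
Lemma~\ref{lem:basic}(a) and Proposition~\ref{prop:link}(b). On the other hand,
$P_h\leq F+\eps$. The support of $F$ lies in a disk of area $\frac12<\lambda$ and
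thus misses some equator, so $\ell_{1,\lambda}(F)=0$. This gives the upper bound.

(b) Now $\p W_\lambda$ is an equator as well. The disks $W_\lambda$ and
$\{x\geq x_0\}$ are different and have the same area, so $W_\lambda$ has points
below $E$. It also has points above $E$. By convexity, $\p W_\lambda$ meets $E$
transversely in exactly two points. The bigon $W_\lambda\cap\{x\leq x_0\}$ lies in
$\{-1-\delta<x\leq-1+3\delta\}$ and thus has area at most $4\delta$. By
Lemma~\ref{lem:bigon}, there is a Hamiltonian diffeomorphism $g$ with
$g(\p W_\lambda)=E$ and $\|g\|\leq 4\delta$.

Since $F$ vanishes near $E$, the function $F\circ g$ vanishes near $\p W_\lambda$.
Hence $(F\circ g)\#H_h$ equals $h(\lambda)$ on $\p W_\lambda$, and
$\ell_{1,\lambda}$ takes the value $h(\lambda)$ on it by
Proposition~\ref{prop:link}(b). The assertion follows from
Lemma~\ref{lem:basic}(b).
\end{proof}

\begin{prop}\label{prop:values}
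For every profile $h$ and every $\lambda\in(2,2+\delta)$ we have
$$
   \bigl|q_\lambda(\Psi_h)-h(\lambda)\bigr|\leq\eps/4.
$$
\end{prop}

\begin{proof}
We evaluate the three terms of $q_\lambda$ on $P_h$.

{\em One circle. }
By Lemma~\ref{lem:one}(a), $\ell_{1,3}(P_h)$ lies in the interval
$[\frac78\eps,\eps]$.

{\em Two circles. }
We shift the sphere to $S(-3+2\delta,3+2\delta)$. By Lemma~\ref{lem:shift}, this
changes $\ell_{2,\lambda}(P_h)$ by at most $8\delta$. Since
$3+2\delta-\lambda>1+\delta$, we can now remove the upper circle
by~\eqref{eq:rule}, with $\kappa=6-2\lambda$. We arrive at $\ell_{1,\lambda}(P_h)$
on $S(-3+2\delta,2\lambda-3+2\delta)$. Here $x_0=\lambda-3+2\delta$ lies between
$-1+2\delta$ and $-1+3\delta$. So Lemma~\ref{lem:one}(b) yields
$$
   |\ell_{2,\lambda}(P_h)-h(\lambda)|\leq 12\delta.
$$

{\em Three circles. }
Now $\kappa=3-\lambda$, and we make four moves:
$$
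\begin{array}{lcll}
   \text{move} & k & \text{sphere} & \text{change at most}\\[2pt]
   \text{shift by }2\delta & 3 & S(-3+2\delta,\ 3+2\delta) & 12\delta\\
   \text{remove the upper circle} & 2 & S(-3+2\delta,\ \lambda+2\delta) & 0\\
   \text{shift by }-4\delta & 2 & S(-3-2\delta,\ \lambda-2\delta) & 16\delta\\
   \text{remove the lower circle} & 1 & S(-\lambda-2\delta,\ \lambda-2\delta) & 0
\end{array}
$$
The second move is allowed as before, and the fourth because
$-3-2\delta+\lambda<-1-\delta$. The last sphere has $x_0=-2\delta$. By
Lemma~\ref{lem:one}(a), $\ell_{3,\lambda}(P_h)$ therefore lies within $28\delta$ of
the interval $[\frac78\eps,\eps]$.

Adding up, we find
$|q_\lambda(\Psi_h)-h(\lambda)|\leq 12\delta+28\delta+\eps/8\leq\eps/4$.
\end{proof}

\subsection{Proof of the main theorem and further consequences}

\begin{proof}[{\bf Proof of the Main Theorem~\ref{thm:main}}]
Identify $\{0,1\}^{\mathbb N}$ with a Cantor set in $(2,2+\delta)$. For each $i$
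choose a profile $h_i$ which on this set equals $\eps$ times the $i$-th
coordinate. Fix an integer $N\geq 8D'/\eps$ and a base equator $E$, and define
$$
   \varphi_i:=\Psi_{h_i}^N,\qquad
   \Phi_n:=\varphi_1^{n_1}\varphi_2^{n_2}\cdots,\qquad
   E_n:=\Phi_n(E)\qquad\text{for }n\in\Z^\infty.
$$
Let $n,n'\in\Z^\infty$ and $m:=n'-n$. The diffeomorphism
$\psi:=\Phi_{n'}\Phi_n^{-1}$ maps $E_n$ to $E_{n'}$. It is a product of conjugates
of the maps $\varphi_i^{m_i}$, with one factor for each $i$ such that $m_i\neq 0$.
Since Hofer's norm is conjugation invariant, we get
$$
   d(E_n,E_{n'})\leq 2N\eps\,|m|.
$$
For the lower bound, choose $\lambda,\lambda'$ in the Cantor set such that
$h_i(\lambda)-h_i(\lambda')$ equals $\eps$ if $m_i>0$ and $-\eps$ if $m_i<0$. The
homogeneous quasimorphism $r:=q_\lambda-q_{\lambda'}$ has defect at most $2D'$, and
Proposition~\ref{prop:values} gives $r(\varphi_i^{m_i})\geq N\eps|m_i|/2$. As
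$\psi$ has at most $|m|$ factors, it follows that
$$
   r(\psi)\geq(N\eps/2-2D')\,|m|\geq N\eps\,|m|/4.
$$
By~\eqref{eq:lower} we have $r(\psi)\leq 6\,d(E_n,E_{n'})$. This proves the theorem
with $c=N\eps/24$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:aut}}]
Choose $\lambda\in(2,2+\delta)$ and a profile with $h(\lambda)=\eps$, and let
$\varphi:=\Psi_h$. Then $q_\lambda(\varphi^n)\geq 3n\eps/4$, so (a) holds with
$c=\eps/4$ by~\eqref{eq:lower}. By Proposition~\ref{prop:vanishing}, $q_\lambda$ is
at most $(m-1)D'$ on a product of $m$ autonomous diffeomorphisms. Hence (b) holds
with $c'=D'/3$ by~\eqref{eq:lipschitz}.
\end{proof}

The same computation shows that no two of our quasimorphisms agree, and more.

\begin{cor}
The quasimorphisms $q_\lambda$, $2<\lambda<2+\delta$, are linearly independent.
\end{cor}

\begin{proof}
Consider $r=\sum_jc_jq_{\lambda_j}$ with distinct $\lambda_j$ and $c_j\neq 0$.
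Choose profiles $h,h'$ with $h(\lambda_j)-h'(\lambda_j)=\eps\,c_j/|c_j|$.
Proposition~\ref{prop:values} gives
$r(\Psi_h)-r(\Psi_{h'})\geq\frac\eps2\sum_j|c_j|>0$.
\end{proof}

Finally, let us return to fibered tori. As in~\cite{CS}, a {\em symplectic
connection} on $\R/\Z\times S^2\to\R/\Z$ is a closed $2$-form $\Om$ which is
nondegenerate on the fibres. We assume that it restricts to the given area form on
each fibre. Its kernel defines the parallel transport and the holonomy.

\begin{cor}\label{cor:tori}
Let $\varphi$ and $c$ be as in Theorem~\ref{thm:aut}, and let $\Om$ be a symplectic
connection with holonomy $\varphi^n$. Suppose that for some function
$H:\R/\Z\times S^2\to\R$ the form $\Om+dH\wedge dt$ vanishes on an embedded torus
which meets each fibre transversely in an equator. Then $\|H\|\geq cn$.
\end{cor}

\begin{proof}
The torus is tangent to the kernel of $\Om+dH\wedge dt$, so the holonomy of this
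connection preserves an equator $E$. In the trivialisation over $[0,1]$ given by
parallel transport for $\Om$, this holonomy is $\varphi^n\circ\phi_K^1$ for a
Hamiltonian $K$ with $\|K\|=\|H\|$. Hence
$\|H\|\geq d(E,\varphi^{-n}(E))=d(\varphi^n(E),E)\geq cn$.
\end{proof}

\appendix

\section{Two facts about equators}

Both lemmas in this appendix are well known. We include proofs for completeness.

\begin{lemma}\label{lem:stab}
Suppose that $\varphi\in\Ham(S^2)$ preserves each of the two open disks bounded by
an equator $E$. Then $\varphi$ is a limit in Hofer's metric of products
$\phi_{H_+}^1\phi_{H_-}^1$, where $H_+$ and $H_-$ have compact supports in these
two disks.
\end{lemma}

\begin{proof}
We may assume that $E=\{x=0\}$. With $\tau_s(\theta,x):=(\theta,sx)$, the
symplectic germs $\tau_s^{-1}\varphi\tau_s$ along $E$ extend smoothly to $s=0$ by
the cotangent lift of $\varphi|_E$ (compare the appendix of~\cite{CS}). Since
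$\varphi|_E$ preserves the orientation, this lift is connected to the identity
through cotangent lifts. We obtain a path of symplectic germs from $\id$ to
$\varphi$, all preserving $E$. It is generated by closed $1$-forms whose pullbacks
to $E$ vanish, and thus by a Hamiltonian that vanishes on $E$.

Cutting off this Hamiltonian close to $E$ produces $\psi\in\Ham(S^2)$ of
arbitrarily small Hofer norm with $\psi=\varphi$ near $E$. Then $\psi^{-1}\varphi$
is a product of compactly supported symplectomorphisms of the two disks. By the
theorems of Smale~\cite{Sma} and Moser, these are generated by compactly supported
Hamiltonians.
\end{proof}

\begin{lemma}\label{lem:bigon}
Suppose that two equators $E,E'$ meet transversely in exactly two points, and that
one of the four complementary bigons has area $a$. Then $E'=g(E)$ for some
$g\in\Ham(S^2)$ with $\|g\|\leq a$.
\end{lemma}

\begin{proof}
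The opposite bigon also has area $a$. The pair $(E,E')$ is diffeomorphic to a pair
of great circles. So there are smooth coordinates $(\theta,y)$ on the complement of
two poles in which $E=\{y=0\}$, the circle $E'$ is a graph over $E$, and the region
between them consists of these two bigons. Replacing $y$ by the integral of the
area density from $0$ to $y$, we may assume that the coordinates are symplectic.
Then $E'$ is the graph of $f'(\theta)$ for a function $f$ with $\min f=0$ and
$\max f=a$. The Hamiltonian $\pm f(\theta)$, cut off near the poles, moves $E$ to
$E'$ and has norm $a$.
\end{proof}

\end{document}
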